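# Strongly explicit near-Ramanujan 2-lift towers of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kharlampovich, Pak and Vdovina constructed strongly explicit towers of 2-lifts of $(p+1)$-regular Ramanujan graphs for primes $p\equiv1\pmod{17}$, with query time $O(n^3)$ at level $n$. For every $d\ge3$ and $\varepsilon>0$, we construct an infinite tower of 2-lifts of simple $d$-regular graphs with query time $n^{1+o(1)}$, all of whose nontrivial eigenvalues have absolute value at most $2\sqrt{d-1}+\varepsilon$. This gives strongly explicit near-Ramanujan graphs of every degree and every large admissible order. When $d-1$ is any prime power, we also construct exactly Ramanujan towers with query time $O(n\log n)$.

## 1. Introduction

For a $d$-regular graph $G$, let $\lambda(G)$ be the norm of its adjacency matrix on the functions of sum zero. We call $G$ *Ramanujan* if $\lambda(G)\le2\sqrt{d-1}$. Such a graph is connected and non-bipartite. By the Alon–Boppana theorem, no smaller constant is possible for an infinite family.

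A *tower* is a sequence of $d$-regular graphs $G_0,G_1,\dots$ with $V(G_n)=[m]\times\{0,1\}^n$, such that deleting the last bit is a two-sheeted covering $G_{n+1}\to G_n$. The edges at each vertex inherit their numbering from $G_0$.

A *query* consists of $n$, a vertex of $G_n$, and $j\in[d]$. It asks for the $j$-th neighbor, and for the sign (straight or crossed) of that edge in the next lift. The sign is read off from one neighbor computation at level $n+1$. A family is *strongly explicit* if one deterministic algorithm answers queries in time polylogarithmic in the number of vertices. Time is measured in bit operations.

### Previous results

**Exact towers.** Kharlampovich, Pak and Vdovina [KPV] construct Ramanujan towers with $m=1$ and query time $O_p(n^3)$, for $d=p+1$ with $p\equiv1\pmod{17}$ prime. Their preprocessing takes time $p^2\operatorname{polylog}p$, and they note that they do not obtain an algorithm polynomial in $(\log p,n)$. A cubic tower is given in [KV], and towers of $q$-fold covers for odd prime powers $q$ in [BGV].

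**Strongly explicit graphs.** Strongly explicit Ramanujan graphs are known when $d-1$ is a prime power [LPS, Mar, Mor]. For general $d$, the best bounds I know are:

- $(2+o_d(1))\sqrt d$, due to Alon [Al];
- $2\sqrt q+(d-1-q)$ for a prime power $q\le d-1$, due to Cioabă and Murty [CM].

For $d=7$ the second bound is about $5.47$, whereas $2\sqrt6<4.90$. For towers of coverings, Makelov [Mak] obtains $d^{1/2+o(1)}$, building on [BT].

**Whole-graph algorithms.** Mohanty, O'Donnell and Paredes [MOP] reach $2\sqrt{d-1}+\varepsilon$ for every $d$, in time polynomial in the number of vertices. Their polylogarithmic-time version needs a random seed, and their base graph depends on the final size. Alon [Al] extends the deterministic result to every large order, and [JMOPT] extends it to large abelian lifts.

Exactly Ramanujan graphs of every fixed degree can now be built in deterministic polynomial time [OAI]. So can the bipartite Ramanujan 2-lifts of [MSS]; see [JSS, Xu]. None of these constructions is strongly explicit.

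### New results

**Theorem 1.** Let $d\ge3$, $\varepsilon>0$ and $g\ge3$. For every sufficiently large $m$ with $dm$ even, there is a tower of simple $d$-regular graphs $G_n$ on $m2^n$ vertices, of girth at least $g$, such that
$$\lambda(G_n)\le2\sqrt{d-1}+\varepsilon\qquad\text{for all }n\ge0.$$
Queries are answered deterministically in time $n^{1+o(1)}$.

Taking $m$ to be a power of two gives one tower that passes through all large orders $2^n$. If we drop the covering maps, we can prescribe the order exactly.

**Theorem 2.** Let $d\ge3$ and $\varepsilon>0$. For every sufficiently large $N$ with $dN$ even, there is a simple $d$-regular graph on $[N]$ with $\lambda\le2\sqrt{d-1}+\varepsilon$. Given $N$ and a vertex, its neighbors are computed deterministically in time $(\log N)^{1+o(1)}$.

To my knowledge, these are the first strongly explicit near-Ramanujan graphs of every degree, with or without the tower structure.

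The next theorem contains the main theorem of [KPV] and extends it to every degree in which strongly explicit Ramanujan graphs are known. As in [KPV], it allows parallel edges, loops and half-loops.

**Theorem 3.** For every prime power $q$ there is a tower of $(q+1)$-regular Ramanujan graphs on $m_q2^n$ vertices with query time $O_q(n\log n)$. If $q=p$ is any odd prime, one can take $m_p=1$. In that case a single algorithm, with $p$ as part of the input and no preprocessing, answers queries in time $O(n\log n)+(\log p)^{O(1)}$.

Theorem 3 uses the classical arithmetic method; its new content is the binary coordinates. The main work is Theorem 1. Its constants are enormous, and I do not remove the $\varepsilon$ when $d-1$ is not a prime power.

### The idea

Suppose that a lift of $Y$ by a large group $W=\mathbb F_2^k$ is near-Ramanujan. We sign its edges by affine functions of the fiber coordinate. After a Fourier transform, the fiber coordinate becomes a *seed* $s\in W$ that selects a signing of $Y$, and each edge shifts the seed.

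Since the lift is near-Ramanujan, most seeds are good. We never need to find a good seed, because shifts of small bias lead out of the set of bad seeds, whatever that set is. We apply this argument to one sparse class of edges at a time.

The resulting condition on the signing holds for every nonzero element of a huge explicit linear space. That space defines the next near-Ramanujan lift, and the process repeats.

## 2. Preliminaries

In Sections 2–5 all graphs are finite and simple, with maximum degree at most $d$. We write $|Y|$ for the number of vertices, and NB for "non-backtracking".

Orient each edge $e$ of $Y$ from $e^-$ to $e^+$. For $a:E(Y)\to W=\mathbb F_2^k$, the *lift* $Y^a$ has vertex set $V(Y)\times W$. It has an edge $(e,w)$ from $(e^-,w)$ to $(e^+,w+a(e))$ for each $e$ and $w$.

By Fourier transform on $W$, the spectrum of $Y^a$ is the union over $y\in W$ of the spectra of $Y$ with signs $(-1)^{y\cdot a(e)}$ (see [BL, JMOPT]). Also, if $Y'$ covers $Y$, then $\lambda(Y)\le\lambda(Y')$.

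### A quadratic form

Fix $\mu\ge\sqrt2$ and put $\kappa=\mu-1/\mu\ge1/\sqrt2$. Let $G$ have edge signs $\sigma_{uv}$, signed adjacency matrix $A$, and degree matrix $D$. Define
$$Q_G(f)=\|f\|^2+\sum_{uv\in E(G)}\frac1\kappa\Big(\frac{f_u^2+f_v^2}{\mu}-2\sigma_{uv}f_uf_v\Big).$$
Its matrix is $\kappa^{-1}\big(\mu I-A+(D-I)/\mu\big)$. Up to scaling, this is the Bethe Hessian, which appears in the Ihara–Bass formula.

We write $\succeq$ for the order on quadratic forms and $1_U$ for the form $\sum_{u\in U}f_u^2$. A scalar $c$ stands for $c\|f\|^2$.

The summand of an edge $uv$ equals
$$\kappa^{-1}\big(\sqrt\mu\,f_u-\sigma_{uv}f_v/\sqrt\mu\big)^2-f_u^2\ \ge\ -f_u^2. \tag{1}$$
When we use (1), we say that the edge is *charged* to $u$. Either endpoint may be chosen.

The signed NB matrix $B_G$ acts on functions on directed edges by
$$(B_G\xi)(u,v)=\sigma_{uv}\sum_{w\sim v,\ w\ne u}\xi(v,w).$$

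**Lemma 4.** If $B_G$ has spectral radius at most $\mu$, then $Q_G\succeq0$.

*Proof.* The matrix $(z^2-1)I-zA+D$ equals $\mu\kappa Q_G$ at $z=\mu$, and is positive definite for large $z$. If $Q_G\not\succeq0$, it therefore has a kernel vector $f\ne0$ at some $z>\mu$.

Put $\xi(u,v)=z\sigma_{uv}f_v-f_u$. Then $\sum_{w\sim v}\xi(v,w)=(z^2-1)f_v$, so $\xi\neq0$. Moreover,
$$(B_G\xi)(u,v)=\sigma_{uv}\big((z^2-1)f_v-\xi(v,u)\big)=z\,\xi(u,v).$$
Thus $z>\mu$ is an eigenvalue of $B_G$, a contradiction. ∎

### Localization

We use the IMS localization formula from the theory of Schrödinger operators. For $U\subseteq V(G)$ and an integer $R\ge1$, let $G[U,R]$ be the subgraph induced on the vertices within distance $R$ of $U$. Put
$$\phi_v=\tfrac\pi2\min\{1,\operatorname{dist}(v,U)/R\},\qquad f'=f\cos\phi,\qquad f''=f\sin\phi.$$
Then $f'$ is supported in $G[U,R]$ and equals $f$ on $U$, while $f''$ vanishes on $U$. On each edge, $1-\cos(\phi_u-\phi_v)\le\pi^2/(8R^2)$. Hence
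$$\big|\langle f,Af\rangle-\langle f',Af'\rangle-\langle f'',Af''\rangle\big|\le\frac{\pi^2d}{8R^2}\|f\|^2. \tag{2}$$
Set $\delta_R=2d/R^2$.

**Lemma 5.** If $Q_G\succeq-c$ and $Q_{G[U,R]}\succeq1_U-c$, then $Q_G\succeq1_U-c-\delta_R$.

*Proof.* Diagonal terms split exactly between $f'$ and $f''$. Since $\pi^2/(8\kappa)<2$, (2) gives
$$Q_G(f)\ge Q_G(f')+Q_G(f'')-\delta_R\|f\|^2.$$
Now $Q_G(f')\ge Q_{G[U,R]}(f')\ge\sum_{u\in U}f_u^2-c\|f'\|^2$, and $Q_G(f'')\ge-c\|f''\|^2$. ∎

Call $U$ *$r$-scattered* in $G$ if no NB walk of length between $1$ and $2r+1$ has both ends in $U$.

In that case $G[U,r]$ is a forest with exactly one vertex of $U$ in each component. To see this, give each of its vertices outside $U$ a parent one step closer to $U$. An edge that does not join a vertex to its parent would, together with the parent paths from its two ends, form a forbidden walk.

**Lemma 6.** If $Q_G\succeq0$ and $U$ is $r$-scattered, then $Q_G\succeq1_U-\delta_r$.

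*Proof.* Charge each edge of the forest $G[U,r]$ to the child. This gives $Q_{G[U,r]}\succeq1_U$. Apply Lemma 5 with $c=0$. ∎

### Walk counts and colorings

**Lemma 7.** Let $Y$ be $d$-regular with $\lambda(Y)\le\nu+(d-1)/\nu$, where $\nu\ge\sqrt{d-1}$. For $k\ge1$, let $A_k$ be the matrix counting NB walks of length $k$ between vertices. Then $A_k$ has eigenvalue $d(d-1)^{k-1}\le d^k$ on constants, and norm at most $2k\nu^k$ on their orthogonal complement.

*Proof.* The first claim is clear. For the second, use the standard identity
$$\sum_{k\ge0}A_kz^k=(1-z^2)\big(I-zA+(d-1)z^2I\big)^{-1}.$$
For $|x|\le\nu+(d-1)/\nu$ we have $1-xz+(d-1)z^2=(1-\theta_1z)(1-\theta_2z)$ with $|\theta_i|\le\nu$. So at the eigenvalue $x$, the coefficient of $z^k$ has absolute value at most $(k+1)\nu^k+(k-1)\nu^{k-2}\le2k\nu^k$. ∎

Call an edge coloring *$r$-rainbow* if the steps of every NB walk of length at most $2r+3$ have distinct colors. Its color classes are matchings, and its pullback to any covering graph is again $r$-rainbow.

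If the girth exceeds $2r+3$, greedy coloring finds an $r$-rainbow coloring with $d^{2r+4}$ colors in polynomial time. Indeed, all such walks are then paths, and each edge conflicts with at most $2\sum_{k=1}^{2r+2}(d-1)^k<d^{2r+4}$ others. Unused colors are allowed.

## 3. A deterministic criterion for good signings

For $0<\varepsilon\le1$ define
$$\begin{gathered}r=\lceil3d/\sqrt\varepsilon\,\rceil,\qquad T=d^{2r+4},\qquad R=rT,\\ k_0=\lceil400d^3/\varepsilon^2\rceil,\qquad\eta=\tfrac14d^{-R-1-k_0},\qquad C=8dk_0/\eta.\end{gathered} \tag{3}$$

**Proposition 8.** Let $Y$ be a $d$-regular graph on $M$ vertices with an $r$-rainbow coloring $E(Y)=E_1\sqcup\dots\sqcup E_T$. Let $W=W_1\oplus\dots\oplus W_T$ with $W_t=\mathbb F_2^{j_t}$, and let $a,b:E(Y)\to W$. Assume:

1. $j_t\ge C(\log_2M+j_1+\dots+j_{t-1})$ for all $t$.
2. $\lambda(Y^a)\le\lambda$, where $2\sqrt{d-1}\le\lambda\le d$.
3. For every $t$ we have $b(E_t)\subseteq W_t$, and $\big|\sum_{e\in E_t}(-1)^{b(e)\cdot w}\big|\le\eta M$ for all nonzero $w\in W_t$.

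Then for every $\tau:E(Y)\to\{\pm1\}$, the adjacency matrix of $Y^a$ with signs
$$\sigma(e,w)=\tau(e)(-1)^{b(e)\cdot w}$$
has norm at most $\lambda+\varepsilon$.

*Proof.* Write $\lambda=\nu+(d-1)/\nu$ with $\sqrt{d-1}\le\nu\le d-1$. We use the forms $Q$ with $\mu=\nu+\varepsilon/2\le d$. Since $\mu/\nu\ge1+\varepsilon/(2d)$, every $k\ge k_0$ satisfies
$$(\mu/\nu)^{k/2}\ge e^{\varepsilon k/(8d)}\ge\frac{\varepsilon^2k^2}{128d^2}\ge3dk. \tag{4}$$

**Step 1: Fourier transform.** The signed edges over $e$ carry the character $w\mapsto(-1)^{s\cdot w}$ on the fiber of $e^-$ to the function
$$w\mapsto\tau(e)(-1)^{(s+b(e))\cdot a(e)}\,(-1)^{(s+b(e))\cdot w}$$
on the fiber of $e^+$. So our matrix is orthogonally equivalent to the adjacency matrix of a signed graph $H$. Its underlying graph is $Y^b$, and the edge $(e,s)$ has sign $\tau(e)(-1)^{(s+b(e))\cdot a(e)}$.

Pull the coloring back to $H$. Let $H_t$ be the spanning subgraph formed by the colors $1,\dots,t$. We prove by induction that
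$$Q_{H_t}\succeq-c_t,\qquad\text{where }c_t=\delta_r+t\delta_R. \tag{5}$$
This is clear for the edgeless graph $H_0$.

**Step 2: subgraphs over small sets.** We claim that $Q_{H'}\succeq0$ for every subgraph $H'\subseteq H$ lying over a set $S\subseteq V(Y)$ with $|S|\le d^{-k_0}M$.

Since $\lambda(Y)\le\lambda$, Lemma 7 and (4) show that the $S\times S$ submatrix of $A_{k_0}$ has norm at most $1+2k_0\nu^{k_0}\le\mu^{k_0}$. The NB walks of $H'$ from a fixed vertex project injectively to NB walks inside $S$. Hence $H'$ has $O(\mu^{\ell k_0})$ NB walks of length $\ell k_0$ as $\ell\to\infty$. Thus $B_{H'}$ has spectral radius at most $\mu$, and Lemma 4 proves the claim.

**Step 3: most seeds are good.** Let $t\ge1$ and assume (5) for $t-1$. Edges of $H_t$ do not change the coordinates in $W_{t+1},\dots,W_T$. We fix these coordinates and treat each choice separately.

The corresponding part of $H_{t-1}$ is a disjoint union of *blocks* $H(s)$, indexed by the *seed* $s\in W_t$. All blocks have the same underlying graph, on
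$$M_t=M|W_1|\cdots|W_{t-1}|$$
vertices. The signs of $H(s)$ are those of $H(0)$ multiplied by $(-1)^{s\cdot a_t(e)}$, where $a_t$ is the $W_t$-component of $a$.

Call $s$ *good* if $Q_{H(s)}\succeq0$, and *bad* otherwise. We claim that at most $\eta|W_t|$ seeds are bad.

Let $k=k_0\lceil\log_2(M_t/\eta)\rceil$. Then $k\le(4k_0/\eta)\log_2M_t$, so $2k\log_2d\le C\log_2M_t\le j_t$. In other words, $|W_t|\ge d^{2k}$.

Expand the squared Frobenius norm $\|B_{H(s)}^{k-1}\|_F^2$. Its terms are indexed by pairs of NB walks of length $k$ with the same first and last directed edges. On averaging over $s$, a term vanishes unless $a_t$ has the same sum along both walks.

Fix the common starting vertex. Project a surviving pair to $Y$, and lift it to $Y^{a_t}$ from a fixed vertex $v$ in the appropriate fiber. This map is injective, and the two lifted walks have the same endpoint. Since $Y^a$ covers $Y^{a_t}$, Lemma 7 applies to $Y^{a_t}$. It bounds the number of such pairs by
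$$\sum_uA_k(v,u)^2\le\frac{d^{2k}}{|W_t|}+4k^2\nu^{2k}\le5k^2\nu^{2k}.$$
Summing over starting vertices, the average of $\|B_{H(s)}^{k-1}\|_F^2$ is at most $5k^2M_t\nu^{2k}$.

If $s$ is bad, then $\|B_{H(s)}^{k-1}\|_F>\mu^{k-1}$ by Lemma 4. By Markov's inequality and (4), the fraction of bad seeds is at most
$$5k^2d^2M_t(\nu/\mu)^{2k}\le M_t(\nu/\mu)^k\le M_t2^{-k/k_0}\le\eta.$$

**Step 4: charging the edges of color $t$.** Consider the sum of the translations of $W_t$ by $b(e)$, over $e\in E_t$. It has eigenvalue $|E_t|\le M$ on constants. By hypothesis 3, its other eigenvalues have absolute value at most $\eta M$. So every set $\Sigma$ of bad seeds satisfies
$$\#\{(e,s)\in E_t\times\Sigma:s+b(e)\in\Sigma\}\le\Big(\frac{M|\Sigma|}{|W_t|}+\eta M\Big)|\Sigma|\le2\eta M|\Sigma|.$$
If $\Sigma\ne\emptyset$, some $s\in\Sigma$ therefore has $s+b(e)\in\Sigma$ for at most $2\eta M$ edges $e\in E_t$.

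Order the seeds as follows. The good seeds come first. Then we repeatedly append such an $s$, with $\Sigma$ the set of bad seeds not yet listed.

An edge of $H$ over $e\in E_t$ joins blocks whose seeds differ by $b(e)$. Charge it to its endpoint in the earlier block, or to either endpoint if the blocks coincide. Let $U_s$ be the set of charged vertices in $H(s)$. Three properties hold.

- No vertex is charged twice, since color $t$ is a matching.
- $U_s$ is $r$-scattered in $H(s)$. A forbidden walk would extend at both ends by edges of color $t$, contradicting the rainbow property.
- If $s$ is bad, then $U_s$ lies over at most $4\eta M$ vertices of $Y$, by the choice of the order.

**Step 5: every block can pay its charges.** If $s$ is good, Lemma 6 gives
$$Q_{H(s)}\succeq1_{U_s}-\delta_r\succeq1_{U_s}-c_t.$$

If $s$ is bad, let $H'=H(s)[U_s,R]$. It lies over at most $4\eta Md^{R+1}=d^{-k_0}M$ vertices of $Y$. Step 2 and Lemma 6 give
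$$Q_{H'}\succeq1_{U_s}-\delta_r\succeq1_{U_s}-c_{t-1}.$$
The induction hypothesis gives $Q_{H(s)}\succeq-c_{t-1}$. By Lemma 5, we again have $Q_{H(s)}\succeq1_{U_s}-c_t$.

Sum over all blocks and add the edges of color $t$, using (1). The terms $1_{U_s}$ cancel, which proves (5). Note that the larger error $\delta_r$ is incurred only once; only $\delta_R$ accumulates.

**Step 6: conclusion.** The graph $H_T=H$ is $d$-regular, so $\kappa Q_H=\mu+(d-1)/\mu-A_H$. By (5), the largest eigenvalue of $A_H$ is at most
$$\mu+\frac{d-1}\mu+\kappa c_T\le\lambda+\frac\varepsilon2+\frac{4d^2}{r^2}\le\lambda+\varepsilon.$$
Replacing $\tau$ by $-\tau$ bounds the smallest eigenvalue. ∎

## 4. Proof of Theorem 1

We may assume that $\varepsilon$ is rational and at most $1/10$, so that $2\sqrt{d-1}+\varepsilon<d$. We build graphs $Y_0,Y_1,\dots$, where $|Y_0|=m$ and $Y_i$ is the lift of $Y_{i-1}$ by a map
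$$a^{(i)}:E(Y_{i-1})\to\mathbb F_2^{n_i}.$$
Adding the fiber bits one at a time refines this sequence to a tower $(G_n)$. Each $G_n$ covers $Y_0$ and is covered by some $Y_i$. So for the spectral claim it suffices to bound $\lambda(Y_i)$.

### 4.1 Parameters

For $i\ge2$, let $\varepsilon_i=\varepsilon/(2i^2)$, and let $r_i,T_i,\eta_i,C_i$ be the numbers (3) for $\varepsilon_i$. Put $K_i=2(C_i+1)^{T_i}$. Then
$$r_i=O(i),\qquad\log\log K_i=O(i),\qquad K_i\ge\max\{64,2/\eta_i\}.$$
Increase $g$ so that
$$2^{\lfloor\max(i-3,0)/4\rfloor}g>2r_i+3\qquad(i\ge2). \tag{6}$$
Define
$$n_1=32\lceil\log_2m\rceil,\qquad n_2=K_2n_1,\qquad n_{i+1}=2^{n_{i-1}/8}\quad(i\ge2).$$
For large $m$ these are all multiples of $8$, and
$$n_i\ge K_in_{i-1}\qquad(i\ge2). \tag{7}$$

To verify (7), note that $n_3\ge m^4\ge n_2^2$ for large $m$. For $i\ge3$, the inequality $n_{i-1}\ge2n_{i-2}$ implies $n_{i+1}\ge n_i^2$. By induction, $n_i/n_{i-1}\ge n_{i-1}$ for all $i\ge3$.

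The sequence $n_i$ grows faster than any fixed iterated exponential of $i$, and each term is nondecreasing in $m$. Hence $n_{i-1}\ge K_i$ for all $i$ beyond a threshold independent of $m$. The finitely many remaining $i\ge3$ are handled by increasing $m$.

Since $\log_2|Y_i|=\log_2m+n_1+\dots+n_i$, (7) gives
$$\log_2|Y_i|\le2n_i\quad(i\ge1),\qquad|Y_{i-2}|\le2^{n_{i-1}/32}=n_{i+1}^{1/4}\quad(i\ge2). \tag{8}$$

### 4.2 The initial segment

We use three facts about a uniformly random simple $d$-regular graph on $m\to\infty$ vertices.

- With probability $1-o(1)$, it has $\lambda\le2\sqrt{d-1}+\varepsilon/2$ [Fr].
- With probability $1-o(1)$, every ball of radius $\lfloor\frac15\log_{d-1}m\rfloor$ contains at most one cycle [LS, Lemma 2.1].
- With probability bounded away from zero, its girth is at least $g$ [Bo].

Let $Y_0$ have all three properties. We also use the following result.

> **[MOP, Theorem 1.2].** Let $G$ be an arbitrary $d$-regular graph on $N$ vertices in which every ball of radius $\rho$ contains at most one cycle, where $\rho\gg(\log\log N)^2$. With probability $1-o(1)$, a uniformly random signing of $G$ has norm at most $2\sqrt{d-1}+o(1)$.

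Apply it to the disjoint union of $L=2^{n_1+n_2}=m^{O(1)}$ copies of $Y_0$. Let $\theta$ be the probability that a random signing of one copy has norm above $2\sqrt{d-1}+\varepsilon/2$. For large $m$ we get $(1-\theta)^L\ge1/2$, so $\theta L<1$.

Now take a uniformly random map $a:E(Y_0)\to\mathbb F_2^{n_1+n_2}$. Each nonzero character turns it into a uniformly random signing. By the union bound, some $a$ satisfies
$$\lambda(Y_0^a)\le2\sqrt{d-1}+\varepsilon/2.$$
Let $a^{(1)}$ consist of its first $n_1$ coordinates. Let $a^{(2)}$ consist of the others, pulled back to $Y_1$. Then $Y_2=Y_0^a$.

The pair $(Y_0,a)$ is a fixed finite object, independent of $n$, and can be found by exhaustive search. Everything after it is given by a formula.

### 4.3 The recursion

Let $i\ge2$, and suppose that $Y_0,\dots,Y_i$ have been built. Put $X_i=Y_{\max(i-3,0)}$. We make three preparations.

- Number the edges of $X_i$ from $1$ to $|E(X_i)|$, and give $X_i$ the greedy $r_i$-rainbow coloring with $T_i$ colors. This is possible by (6) and the girth bound proved inductively in §4.4.
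- Split each $w\in\mathbb F_2^{n_i}$ into blocks $w^{(1)},\dots,w^{(T_i)}$. For $t<T_i$, block $t$ has length $2C_i(C_i+1)^{t-1}n_{i-1}$, and the last block takes the remaining bits. By (7) and (8), these lengths satisfy hypothesis 1 of Proposition 8 for $Y=Y_{i-1}$.
- Put $h=n_{i-1}/4$. Let $\mathbb F$ be the field of order $2^h=n_{i+1}^2$, with trace $\operatorname{Tr}:\mathbb F\to\mathbb F_2$. For a bit string $z=(z_0,z_1,\dots)$ and $\gamma\in\mathbb F$, write $z(\gamma)=\sum_jz_j\gamma^j$.

An edge of $Y_i$ is a pair $(e,w)$ with $e\in E(Y_{i-1})$ and $w\in\mathbb F_2^{n_i}$. In turn, $e=(e',u)$ with $e'\in E(Y_{i-2})$ and $u\in\mathbb F_2^{n_{i-1}}$.

Read the first $3h$ bits of $u$ as three elements $\alpha,\beta,\gamma\in\mathbb F$. Let $t$ be the color and $\iota$ the number of the image of $e$ in $X_i$. For $0\le j<n_{i+1}$, define
$$a^{(i+1)}(e,w)_j=\operatorname{Tr}\big(\alpha^j\beta\,w^{(t)}(\gamma)\big)+\mathbf 1[\,j=n_{i+1}-\iota\,]. \tag{9}$$
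The first term will control the spectrum, and the second will increase the girth.

### 4.4 Girth

We show that $\operatorname{girth}(Y_{i+1})\ge2\operatorname{girth}(X_i)$, adapting the usual argument for mod-2 homology covers. By induction this gives $\operatorname{girth}(Y_i)\ge2^{\lfloor i/4\rfloor}g$, which is what §4.3 requires.

Suppose that $Y_{i+1}$ has a cycle of length $\ell<2\operatorname{girth}(X_i)\le2|X_i|$. The values (9) sum to zero along its projection to $Y_i$.

The sum of the trace terms has the form $x_j=\sum_{k=1}^{\ell}\operatorname{Tr}(\alpha_k^j\theta_k)$ with $\alpha_k,\theta_k\in\mathbb F$. This sequence satisfies a monic linear recurrence of order at most $\ell h$, given by the product of the minimal polynomials of the $\alpha_k$.

By (8) and $h=2\log_2n_{i+1}$, we have $\ell h+|E(X_i)|\le n_{i+1}$ when $m$ is large. So the indicator terms vanish for $j<\ell h$. Hence $x_j=0$ for these $j$, and therefore for all $j$.

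It follows that the indicator terms also sum to zero. This means that the projection of the cycle to $X_i$ traverses every edge an even number of times. That projection is a closed NB walk, so its edge set contains a cycle. Thus $\ell\ge2\operatorname{girth}(X_i)$, a contradiction.

### 4.5 Spectrum

We prove by induction that, for $i\ge2$,
$$\lambda(Y_i)\le\lambda_i:=2\sqrt{d-1}+\frac\varepsilon2+\sum_{k=2}^{i-1}\varepsilon_k<2\sqrt{d-1}+\varepsilon.$$
The case $i=2$ is §4.2.

The new eigenvalues of $Y_{i+1}$ are those of the signings $(-1)^{y\cdot a^{(i+1)}}$ of $Y_i$, for $y\ne0$. Fix such a $y$. By (9),
$$y\cdot a^{(i+1)}(e,w)=\operatorname{Tr}\big(y(\alpha)\,\beta\,w^{(t)}(\gamma)\big)+y_{n_{i+1}-\iota}.$$
The first term is linear in $w^{(t)}$, so it equals $b(e)\cdot w$ for some $b(e)\in W_t$. The second term depends only on $e$. The signing therefore has the form in Proposition 8, with $Y=Y_{i-1}$ and $Y^a=Y_i$. Hypothesis 1 was checked in §4.3, and hypothesis 2 is the induction hypothesis.

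Hypothesis 3 is the powering argument of [AGHP]. Fix a color $t$ that occurs, and a nonzero $z\in W_t$. The color of $e=(e',u)$ depends only on $e'$. So $(\alpha,\beta,\gamma)$ is uniform in $\mathbb F^3$ when $e$ is uniform in $E_t$. Averaging first over $\beta$ gives
$$\mathbb E_{e\in E_t}(-1)^{b(e)\cdot z}=\Pr[\,y(\alpha)z(\gamma)=0\,]\le\frac{n_{i+1}+n_i}{|\mathbb F|}\le\frac2{n_{i+1}}\le\eta_i.$$
Since $|E_t|\le|Y_{i-1}|$, hypothesis 3 holds.

Proposition 8 now bounds every new eigenvalue in absolute value by $\lambda_i+\varepsilon_i=\lambda_{i+1}$.

### 4.6 Running time

To traverse an edge, take the step in $Y_0$ and then update the fiber coordinates in order. Once both endpoints in $Y_i$ are known, so is the edge $(e,w)$ of $Y_i$. In either direction of traversal, we then add (9) to the next fiber coordinate. For the last coordinate, we compute only the bits present in $G_n$.

Stages $i\le3$ take constant time. For $i\ge4$, (8) gives $|X_i|\le2^{2n_{i-3}}=n_{i-1}^{16}$. Each of the following tasks then takes time $n_{i-1}^{O(1)}$:

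- listing $Y_0,\dots,Y_{i-3}$ in turn by (9), and coloring $X_i$;
- constructing $\mathbb F$ by Shoup's deterministic algorithm [Sh];
- computing $n_{i+1}$ and the $T_i\le\log_2n_i$ block lengths in binary.

After that, Horner's rule evaluates $w^{(t)}(\gamma)$ in $O(n_i)$ field operations. Each output bit needs one more multiplication and one trace. So the first $j$ bits of (9) cost $(n_i+j)\,n_{i-1}^{O(1)}$.

Finally, $\log n_{i-1}/\log n_i=n_{i-3}/n_{i-2}\to0$. A query at level $n$ has $O(\log n)$ stages, each with $n_i+j\le n+1$. The total time is $n^{1+o(1)}$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

We use Alon's device [Al] of deleting distant vertices and matching their neighbors. The tower tells us where such vertices are.

Choose $r$ with $2d/r^2\le\varepsilon/2$, and a large integer $m_0>d^{2r+4}$. For each even $m\in[m_0,2m_0]$, fix a tower from Theorem 1 with girth greater than $2r+3$ and spectral bound $\lambda=2\sqrt{d-1}+\varepsilon/2$. Number the vertices of its base so that the last two are at distance greater than $2r+3$.

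Given $N\ge m_0$, choose $n$ with $m_0\le N/2^n<2m_0$. Let $m$ be the least even integer that is at least $N/2^n$, and put $k=m2^n-N$. Then $0\le k<2^{n+1}$, and $kd$ is even.

Delete the last $k$ vertices of $G_n$ in lexicographic order. They lie over the last two base vertices, so every NB walk of positive length with both ends deleted is longer than $2r+3$. Hence their $kd$ neighbors are distinct and undeleted, and form an $r$-scattered set $U$ in the remaining graph.

List $U$ by the pairs (deleted vertex, edge number), and match consecutive entries. The result is a simple $d$-regular graph $G$ on $[N]$. A neighbor in $G$ is found with $O(1)$ queries to $G_n$.

Apply (2) to $G$ and $U$, with radius $r$. The error term is at most $(\varepsilon/2)\|f\|^2$.

The graph $G[U,r]$ is a forest, since it consists of trees rooted in $U$ and a matching of their roots. Thus
$$|\langle f',A_Gf'\rangle|\le2\sqrt{d-1}\,\|f'\|^2.$$
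The function $f''$ vanishes on $U$. Extending it by zero gives
$$\langle f'',A_Gf''\rangle=\langle f'',A_{G_n}f''\rangle.$$
This is always at least $-\lambda\|f''\|^2$. It is at most $\lambda\|f''\|^2$ whenever $\sum_vf''_v=0$, which is one linear condition on $f$.

By the Courant–Fischer theorem, all eigenvalues of $G$ except the largest lie in $[-\lambda-\varepsilon/2,\lambda+\varepsilon/2]$. ∎

## 6. Proof of Theorem 3

### 6.1 Arithmetic input

Let $\mathcal B$ be a totally definite quaternion algebra over a totally real field $F$, split at a prime $\mathfrak p$ of norm $q$. The group $\mathcal B^\times/F^\times$ acts on the $(q+1)$-regular Bruhat–Tits tree $\mathcal T$ at $\mathfrak p$. An element $x$ swaps the two sides of $\mathcal T$ exactly when $v_{\mathfrak p}(\operatorname{nrd}x)$ is odd.

Let $\mathcal B^1$ be the norm-one group. A *congruence group* is a group $\Gamma=\mathcal B^1(F)\cap\mathcal K$, where $\mathcal K$ is a compact open subgroup of $\mathcal B^1$ over the finite adeles away from $\mathfrak p$. We use two standard facts.

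- **(A)** $\Gamma$ acts on $\mathcal T$ with finite stabilizers and finitely many orbits. It is dense in $\mathcal K$, by strong approximation [Vi].
- **(B)** On $\Gamma$-invariant functions on $\mathcal T$, every adjacency eigenvalue other than $\pm(q+1)$ has absolute value at most $2\sqrt q$.

Fact (B) follows from the Jacquet–Langlands correspondence and the Ramanujan–Petersson theorem in weight two. See [Lu, Chapter 7] for $F=\mathbb Q$, and [Li] and [Bl, Theorem 1] in general.

**Lemma 9.** Let $\Delta\le\mathcal B^\times/F^\times$ act freely on the vertices of $\mathcal T$, with $m$ orbits. Suppose that its side-preserving subgroup has index two and is the image of a congruence group $\Gamma$. Let $\Omega_0\leftarrow\Omega_1\leftarrow\cdots$ be two-to-one maps of $\Delta$-sets, with $|\Omega_n|=2^n$. Suppose that $\Gamma$ is transitive on each $\Omega_n$, with congruence stabilizers. Then the graphs $\Delta\backslash(\mathcal T\times\Omega_n)$ form a Ramanujan tower on $m2^n$ vertices.

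*Proof.* Choose orbit representatives $v_1,\dots,v_m$. Write the $j$-th neighbor of $v_k$ as $x_{kj}v_{k'}$ with $x_{kj}\in\Delta$. The quotient has vertex set $[m]\times\Omega_n$, and the $j$-th neighbor of $(k,t)$ is
$$(k',\,x_{kj}^{-1}t). \tag{10}$$
So consecutive graphs are 2-lifts.

The quotient is also $\Delta_n\backslash\mathcal T$, where $\Delta_n$ is the stabilizer of a point of $\Omega_n$. It is therefore connected. Since $\Gamma$ is already transitive on $\Omega_n$, the group $\Delta_n$ contains a side-swapping element, so the quotient is not bipartite. Now apply (B) to the point stabilizer in $\Gamma$. ∎

### 6.2 Odd primes

Let $\mathcal O$ be the Hurwitz order in the rational Hamilton quaternions. It is Euclidean, and $\mathcal O^\times/\{\pm1\}\to(\mathcal O/2\mathcal O)^\times$ is a bijection. So each right ideal of odd norm has a generator in $1+2\mathcal O$, unique up to sign.

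Let $\Delta$ be the projective image of the elements of $1+2\mathcal O$ whose norm is a power of $p$. The vertices of $\mathcal T$ are the right ideals of $p$-power norm, up to scaling. So $\Delta$ acts simply transitively on them, as in [LPS]. Its side-preserving subgroup is the image of
$$\Gamma=\{x\in1+2\mathcal O[1/p]:\operatorname{nrd}x=1\}.$$

Put $\omega=(-1+\mathbf i+\mathbf j+\mathbf k)/2$, $\varpi=\mathbf i-\mathbf j$, and $\Lambda=\mathbb Z_2[\omega]$. Then
$$\varpi^2=-2,\qquad\varpi z=\bar z\varpi\quad(z\in\Lambda),\qquad\mathcal O\otimes\mathbb Z_2=\Lambda\oplus\varpi\Lambda.$$
Let $\mathcal U=1+2(\mathcal O\otimes\mathbb Z_2)$. Each coset in $\mathcal U/(1+2\Lambda)$ has a unique representative $1+2\varpi t$ with $t\in\Lambda$. For $x=a+2\varpi b\in\mathcal U$,
$$x(1+2\varpi t)=(a-8\bar bt)+2\varpi(\bar at+b).$$
So $\mathcal U$ acts transitively on $\Lambda$ by
$$x\cdot t=\frac{\bar at+b}{a-8\bar bt}, \tag{11}$$
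and scalars act trivially.

The norm $1+2\Lambda\to\mathbb Z_2^\times$ is onto, because $\Lambda$ is unramified and $\Lambda^\times=\langle\omega\rangle\times(1+2\Lambda)$. Hence the norm-one subgroup of $\mathcal U$ is already transitive on $\Lambda$.

Subtraction in (11) gives
$$x\cdot t-x\cdot t'=\frac{\operatorname{nrd}x}{(a-8\bar bt)(a-8\bar bt')}\,(t-t'),$$
and the fraction lies in $1+2\Lambda$. Multiplication by $1+2\Lambda$ preserves
$$L_n=2^{\lceil n/2\rceil}\mathbb Z_2+2^{\lfloor n/2\rfloor}\mathbb Z_2\,\omega.$$
So the action descends to $\Omega_n=\Lambda/L_n$. We identify this set with $\{0,1\}^n$ by interleaving the binary digits of the two coordinates.

Point stabilizers are open, and $\Gamma$ is transitive on $\Omega_n$ by (A). Lemma 9 applies with $m=1$. Formula (11) is evaluated in time $O(n\log n)$, using fast multiplication [HH] and Newton inversion.

It remains to compute a generator from its label in time $(\log p)^{O(1)}$.

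1. Solve $u^2+v^2\equiv-1\pmod p$. This can be done deterministically in time $(\log p)^{O(1)}$ [Wo].
2. Identify $\mathcal O/p\mathcal O$ with $M_2(\mathbb F_p)$ by $\mathbf i\mapsto\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\mathbf j\mapsto\left(\begin{smallmatrix}u&v\\v&-u\end{smallmatrix}\right)$.
3. Regard the label as a line in $\mathbb F_p^2$, and lift a matrix with that image to $z\in\mathcal O$. The corresponding right ideal of norm $p$ is $p\mathcal O+z\mathcal O$.
4. Find a generator by Euclid's algorithm, in which each step at least halves the norm. Multiply it on the right by a unit to put it in $1+2\mathcal O$.

The reverse label is the image of the conjugate generator modulo $p$.

### 6.3 All prime powers

Let $q=p^f$. We first choose a totally real field $F$ with distinct primes $\mathfrak p,\mathfrak q$ such that $\mathfrak p$ has norm $q$ and $F_{\mathfrak q}=\mathbb Q_2$. By weak approximation and Krasner's lemma, there is a monic rational polynomial of degree $f+1$ with these properties:

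- all its roots are real;
- over $\mathbb Q_p$, it defines the product of $\mathbb Q_p$ and the unramified extension of degree $f$;
- it has a root in $\mathbb Q_2$;
- it is irreducible over $\mathbb Q_\ell$ for some other prime $\ell$.

Let $F$ be the field it defines.

By the Chinese remainder theorem, choose $\pi_0\in\mathcal O_F$ with $v_{\mathfrak p}(\pi_0)=1$ and $\pi_0\equiv-1\pmod{\mathfrak q^3}$. Adding a large multiple of $8p^2$ makes it totally positive. Define $\mathcal B$ by
$$\mathbf i^2=-\pi_0,\qquad\mathbf j^2=1-8p,\qquad\mathbf{ij}=-\mathbf{ji}.$$
This algebra is totally definite. It is split at $\mathfrak p$, since $1-8p$ is a square in $\mathbb Q_p$. At $\mathfrak q$ it has the splitting
$$\psi(\mathbf i)=\sqrt{-\pi_0}\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\psi(\mathbf j)=\begin{pmatrix}0&1-8p\\1&0\end{pmatrix}.$$

Let $\Gamma$ consist of the norm-one elements $x$ with $\psi(x)\in I+4M_2(\mathbb Z_2)$ whose coordinates in the basis $1,\mathbf i,\mathbf j,\mathbf{ij}$ are integral away from $\mathfrak p$ and $\mathfrak q$. This is a torsion-free congruence group, so by (A) it acts freely on the vertices of $\mathcal T$.

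The element $\mathbf i$ normalizes $\Gamma$, has central square, and swaps the sides of $\mathcal T$. Hence the projective image $\Delta$ of $\Gamma\cup\Gamma\mathbf i$ is a group that acts freely on the vertices, with finitely many orbits.

Through $\psi$, the group $\Delta$ acts on $4\mathbb Z_2$ by fractional-linear maps. They are isometries, since their determinants and denominators are units. So $\Delta$ acts on $\Omega_n=4\mathbb Z_2/2^{n+2}\mathbb Z_2$, and the point stabilizers in $\Gamma$ are congruence groups. By (A), the closure of $\psi(\Gamma)$ contains all translations by $4\mathbb Z_2$, so $\Gamma$ is transitive on $\Omega_n$. Lemma 9 applies.

Formula (10) involves finitely many matrices, whose entries are fixed algebraic elements of $\mathbb Z_2$. Newton iteration computes these entries to $n+O(1)$ digits, and evaluates the maps, in time $O_q(n\log n)$. This proves Theorem 3. ∎
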